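\documentclass[]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sW}{\mathsf W}
\newcommand{\err}{\operatorname{err}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title{Failure of the $C^r$ weak Palis conjecture\\ for nonsingular flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the weak Palis conjecture is false in high regularity and high dimension. On every closed connected manifold of large dimension and zero Euler characteristic, and for every large $r$ including $r=\infty$, there is a nonempty $C^r$ open set of vector fields with neither singularities nor periodic orbits. The conjecture fails for diffeomorphisms as well. The examples come from a map which simulates itself at a smaller scale and, while doing so, cancels the main effect of every smooth perturbation.
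\end{abstract}
\textrm{\small{\bf MSC 2020}: 37C20, 37C27, 37C29, 37C10, 37B20}

\section{Introduction}

A transverse homoclinic orbit forces a horseshoe, and with it infinitely many periodic orbits. At the opposite end are the Morse-Smale systems, whose recurrence is reduced to finitely many hyperbolic critical elements. Both kinds of behavior survive perturbation. Palis proposed that together they leave no room for any other open class.

\smallskip
\textbf{Weak Palis Conjecture}~\cite{Pa00,Pa05}. \textit{For $r\geq1$, every system is a $C^r$ limit of Morse-Smale systems or of systems with a horseshoe.}
\smallskip

For $C^1$ diffeomorphisms this was proved by Pujals-Sambarino~\cite{PS00} on surfaces, by Bonatti-Gan-Wen~\cite{BGW07} in dimension three, and by Crovisier~\cite{Cr10} in general. For $C^1$ flows it was proved by Gan-Yang~\cite{GY18} in dimension three, and by Xiao-Zheng~\cite{XZ} for nonsingular flows in any dimension. Gan-Yang-Zheng~\cite{GYZ} treat Lyapunov stable classes with singularities. These works rest on Pugh's closing lemma~\cite{Pu67} and its descendants.

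For $r>1$, closing lemmas have been obtained in special settings~\cite{AI16,GS}, and Gutierrez~\cite{Gu87} showed that local perturbations are not enough. Flows without periodic orbits were built by Wilson~\cite{Wi66}, Schweitzer~\cite{Sc74} and Kuperberg~\cite{Ku94} in connection with the Seifert conjecture. These constructions give individual flows, not open sets. Kuperberg flows can in fact be $C^\infty$ limits of flows with horseshoes~\cite{HR18}. The example closest to ours is Herman's open set of Hamiltonians having no periodic orbit on an interval of energy levels~\cite{He91}. There the symplectic form freezes a Diophantine frequency, so the perturbations must be Hamiltonian.

In this paper we find flows whose lack of periodic orbits survives all smooth perturbations.

Let $M$ be a closed connected $C^\infty$ manifold and $\mathcal X^r(M)$ the space of $C^r$ vector fields on $M$. As in~\cite{XZ}, $\mathcal{NS}$, $\mathcal{MS}$ and $\mathcal{HS}$ denote the nonsingular fields, the Morse-Smale fields and the fields with a horseshoe. Recall that $\mathcal{NS}\neq\emptyset$ exactly when $\chi(M)=0$. Below, $d_0$ and $r_0$ are absolute constants. They are large, and we do not estimate them.

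\smallskip
\textbf{Theorem 1}. \textit{Let $\dim M\geq d_0$, $\chi(M)=0$ and $r_0\leq r\leq\infty$. Then $\mathcal X^r(M)$ contains a nonempty open set of vector fields with no singularity and no periodic orbit. In particular $\mathcal{MS}\cup\mathcal{HS}$ is not $C^r$ dense in $\mathcal{NS}$.}
\smallskip

Thus the theorem of~\cite{XZ} has no $C^r$ analogue, and the Seifert conjecture fails on an open set of flows on every sphere of large odd dimension. The conclusion is global: no orbit anywhere in $M$ can be closed by a small perturbation.

\smallskip
\textbf{Theorem 2}. \textit{Let $\dim M\geq d_0$ and $r_0\leq r\leq\infty$. Both $\mathcal X^r(M)$ and $\mathrm{Diff}^r(M)$ contain a nonempty open set of systems whose chain recurrent set is the union of finitely many hyperbolic fixed points and a nonempty compact set without fixed or periodic points.}
\smallskip

These systems are not Axiom A, and they have no homoclinic orbit and no heterodimensional cycle. So they also refute, for $r\geq r_0$, the stronger conjecture of Palis~\cite{Pa00} that hyperbolicity, homoclinic tangencies and cycles are together dense.

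Both theorems are deduced from a local statement. A \textit{box} is a product of compact intervals. For a union $U$ of boxes, $aU$ is obtained by scaling each box by the factor $a$ about its center.

\smallskip
\textbf{Theorem 3}. \textit{There are $n_0$ and $r_1$ with the following property. For every $n\geq n_0$ there are a finite union $U\subset\R^n$ of disjoint boxes, one of these boxes $U_*$, and a $C^\infty$ map $f:U\to\R^n$ which embeds each box, such that for every $g$ sufficiently $C^{r_1}$ close to $f$:}
\begin{enumerate}
\item \textit{every bi-infinite orbit of $g$ in $U$ lies in $\frac12U$;}
\item \textit{$g$ has no periodic orbit in $U$;}
\item \textit{the forward orbit of every point of $\frac12U_*$ stays in $\frac12U$ forever.}
\end{enumerate}

The map $f$ is a small computer. Its return map to a family of tiny boxes is, after rescaling, almost exactly $f$. Along the way the tiny boxes visit each piece of $U$ in many positions, chosen so that the contributions of any polynomial perturbation cancel up to a change of coordinates. The Taylor remainder is contracted by the rescaling, provided $r_1$ is large. Hence renormalization maps a neighborhood of $f$ into itself. It also shortens periodic orbits, so there are none.

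Several ideas are borrowed. Self-simulation as a means of correcting errors is due to G\'acs~\cite{Ga86}, and our self-reference is of the kind used by Durand-Romashchenko-Shen~\cite{DRS12}. Machines were realized as smooth maps by Moore~\cite{Mo91}. Cancelling a systematic error by repeating it in different frames, with faulty changes of frame, comes from dynamical decoupling in quantum control~\cite{VK03,KV09}. Plugs are due to Wilson~\cite{Wi66}.

\smallskip
\textbf{Question}. Does the weak Palis conjecture hold for $r=2$, or for smooth surface diffeomorphisms? Is there an open set of diffeomorphisms of a closed manifold with no periodic point at all?
\smallskip

The rest of the paper is arranged in the following way:
\begin{itemize}
\item Section 2 fixes notations and states the known results that we use;
\item Section 3 deduces Theorems 1 and 2 from Theorem 3;
\item Section 4 constructs compositions of elementary maps which cancel their own errors;
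\item Section 5 constructs the map $f$;
\item Section 6 studies its renormalization and proves Theorem 3.
\end{itemize}

\section{Preliminaries}

\subsection{Definitions and notations}

The pullback of a vector field $v$ by a local diffeomorphism $\Phi$ is $\Phi^*v=(D\Phi)^{-1}\,v\circ\Phi$.

A point is \textit{chain recurrent} if it lies on periodic $\epsilon$-pseudo-orbits for all $\epsilon>0$. The chain recurrent set depends upper semicontinuously on the system. A chain recurrent orbit cannot enter a trapping region from outside. If $X_j\to X$, then any Hausdorff limit of periodic orbits of $X_j$ is a compact invariant set on which $X$ is chain transitive.

\subsection{Some known results}

\begin{lem}\label{NH}\cite[Theorem 4.1]{HPS77}
Let $S$ be a closed invariant submanifold of a smooth flow or diffeomorphism, and let $k<\infty$. Suppose the normal directions are contracted, or expanded, strongly enough that $S$ is $k$-normally hyperbolic. Then every $C^k$ close system has an invariant $C^k$ submanifold $S'$, which is $C^k$ close to $S$ and contains all complete orbits that stay near $S$. In the contracting case, the forward orbit of any point near $S$ stays uniformly close to that of a nearby point of $S'$.
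\end{lem}

\begin{lem}\label{round}\cite{As75,Me68}
If $\dim M\geq4$ and $\chi(M)=0$, then $M$ has a Morse-Bott function whose critical set is a finite union of circles.
\end{lem}

Indeed $M$ carries a nonsingular Morse-Smale flow by~\cite{As75}, and one takes its energy function~\cite{Me68}.

\begin{lem}\label{prouhet}\emph{(Prouhet, see~\cite{Wr59})}
For integers $T,r\geq2$, the set $\{0,\dots,T^r-1\}$ can be divided into $T$ parts on which every polynomial of degree less than $r$ has the same sum.
\end{lem}

We also use a classical fact about $SL(b,\R)$, $b\geq3$. The homogeneous vector fields on $\R^b$ of degree $j\geq1$ are the direct sum of two irreducible modules: the divergence free fields, and the radial fields $p(x)\,x$. All these modules are pairwise nonisomorphic, and only the line of the Euler field $x$ is trivial.

\section{Proof of the main theorem}

In this section we assume Theorem 3. Put $r_0=r_1+2$ and $d_0=2n_0+5$.

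\subsection{An invertible model}

\begin{lem}\label{invertible}
For $n\geq n_0$ there are a diffeomorphism $F$ of $\R^{n+1}$, isotopic to the identity with compact support, a finite union $V$ of disjoint boxes, and a nonempty open set $O$, with the following properties. Complete orbits of $F$ in $V$ lie in $\frac12V$. If $G$ is $C^{r_0}$ close to $F$, then $G$ has no periodic orbit in $0.9V$, and its forward orbits from $O$ stay in $0.55V$.
\end{lem}

\begin{proof}
Let $V=U\times[-1,1]$. Over the box $U_e$ of $U$ put $F(x,h)=(f(x),q_e\pm\epsilon h)$. Here the $q_e\in(-\frac14,\frac14)$ are distinct, and the sign makes $F$ preserve orientation. For small $\epsilon$ this embeds a neighborhood of $V$. By the disc theorem it extends as required. The first assertion follows from item 1 of Theorem 3.

Write $DG=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and let $\beta(x)$ be a cutoff equal to $1$ near $U$. For $\ell:\R^n\times[-1,1]\to\R^n$ consider the operator
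\[\ell\longmapsto\beta\,\big(a-(\ell\circ G)c\big)^{-1}\big(d\,\ell\circ G-b\big).\]
If $\epsilon$ is small and $G$ is close to $F$, it preserves a small $C^{r_1+1}$ ball and contracts the $C^0$ norm. Its fixed point is therefore $C^{r_1}$ small, and the line field $(\ell,1)$ is $G$-invariant over a neighborhood of $U$.

Let $p$ be the projection to $\{h=0\}$ along this line field. Then $p\circ G=g\circ p$ on $V$, where $g$ is $C^{r_1}$ close to $f$. Items 2 and 3 of Theorem 3 give the conclusion, with $O$ the interior of $0.4(U_*\times[-1,1])$.
\end{proof}

\subsection{A robust plug}

\begin{lem}\label{plug}
For $s\geq n_0+2$ there are a compact cylinder in $\R^s\times\R$, a ball $O'$ in its bottom, and a smooth nonsingular field $P$, equal to $\partial_t$ outside the interior of the cylinder, with the following property. Every field $C^{r_0}$ close to $P$ has no periodic orbit in the cylinder, and its forward orbits from $O'$ never leave the cylinder.
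\end{lem}

\begin{proof}
Take $n=s-2$ and suspend $F$ by its isotopy. Embed a large invariant solid torus of the suspension in $\R^s$, and extend the field to a compactly supported field $Y$. For $0<a\leq1$ let $Q_a$ be the union of the orbit arcs from $aV$ with time in $[-\frac a{10},1+\frac a{10}]$. Then $Q_a\subset\operatorname{int}Q_{a'}$ for $a<a'$, and the maximal invariant set $\Lambda$ of $Q_1$ lies in $Q_{1/2}$.

Let $\psi_0(t)$ be negative on $(0,1)$, positive off $[0,1]$ and equal to $1$ for large $|t|$, with $|\psi_0'|$ very large at $0$ and $1$. Put
\[P=\beta(t)Y(x)+\psi(x,t)\,\partial_t,\]
where $\beta$ has compact support and equals $1$ near $[0,1]$. We choose $\psi$ so that:
\begin{itemize}
\item $\psi=\psi_0(t)$ for $x\in Q_{0.7}$, and $\psi=1$ outside a compact set;
\item $\psi>0$ outside $Q_{0.75}\times[0,1]$;
\item $\psi$ is so large on $(Q_1\setminus Q_{0.8})\times[0,1]$ that no orbit crosses this shell while $0\leq t\leq1$.
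\end{itemize}
The field $P$ is nonsingular. A bounded complete orbit stays in $0\leq t\leq1$ and meets $Q_{0.8}\times[0,1]$. So it stays over $Q_1$, hence over $\Lambda$. Therefore every compact chain transitive set lies in $\Lambda\times\{0\}$ or $\Lambda\times\{1\}$.

Let $P'$ be close to $P$. Its periodic orbits in the cylinder lie near $\Lambda\times\{j\}$, for $j=0$ or $1$. Cut off $P'-P$ outside a neighborhood of $Q_{0.6}\times\{j\}$. This gives a perturbation of $Y+\psi_0\partial_t$ near the sphere $S^s\times\{j\}$, to which Lemma~\ref{NH} applies. The flow on the invariant graph has a return map close to $F$. By Lemma~\ref{invertible} there is no such periodic orbit.

For $j=0$ the graph is attracting. So the same two lemmas give an open set of points near $O\times\{0\}$, with $t<0$ and independent of $P'$, whose forward orbits stay near $Q_{0.55}\times\{0\}$. The backward $P$-orbits of these points reach the bottom of the cylinder. Take for $O'$ a small ball whose closure is carried by $P$ into this open set.
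\end{proof}

\subsection{Proof of Theorems 1 and 2}

\textit{Proof of Theorem 1}. We first build an attracting solid torus. Let $E$ be a Euclidean bundle of rank $s\geq n_0+2$ over the circle. It is flat, and we use local coordinates $(\vartheta,\xi)$. Given $\delta>0$, start with the field
\[\partial_\vartheta-\big(b(\vartheta)+b'(|\xi|)\big)\,\xi\cdot\partial_\xi.\]
Here $b\geq0$ vanishes on an arc $I$, and $b'\geq0$ vanishes exactly on $[0,\delta/2]$. Insert a rescaled plug in $I\times\{|\xi|<\delta/2\}$, with $O'$ centered on the core. Take $b$ so large on the other arc that orbits which cross that arc from $|\xi|\leq2\delta$ arrive well inside $O'$. Call the resulting field $X^s$.

No field close to $X^s$ has a periodic orbit in $|\xi|\leq2\delta$. Such an orbit cannot lie in the plug. So it crosses the other arc, enters $O'$, and never leaves the plug again, which is absurd.

Now let $L$ be given by Lemma~\ref{round}, with distinct critical values. Near a critical circle, the Morse-Bott lemma gives $L=c+|\xi^s|^2-|\xi^u|^2$ on a sum $E^s\oplus E^u$ of Euclidean bundles. One of them has rank at least $n_0+2$. Suppose it is $E^s$; otherwise use $-L$ and reverse time. On $\{|\xi^s|,|\xi^u|\leq3\delta\}$ put
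\[X=X^s+\kappa\,\xi^u\cdot\partial_{\xi^u}.\]
For $\kappa$ large, $dL(X)<0$ outside the small tube $\{|\xi^s|,|\xi^u|\leq\delta\}$. Glue these fields to $-\nabla L$. We obtain a nonsingular field $X$ on $M$, with $dL(X)<0$ outside the small tubes.

A chain recurrent orbit of $X$ stays in one slab $|L-c|\leq2\delta^2$, and visits its small tube at arbitrarily negative times. It has $\xi^u=0$, since otherwise it leaves the slab. So the chain recurrent set lies in the solid tori $\{|\xi^s|\leq\delta,\ \xi^u=0\}$, and periodic orbits of nearby fields lie near them.

Extend $X^s$ to the bundle of spheres compactifying $E^s$, and cut off the perturbation. For $\kappa$ large, Lemma~\ref{NH} turns such a periodic orbit into a periodic orbit, in $|\xi^s|\leq2\delta$, of a field close to $X^s$. There is none. Since $X$ is $C^\infty$, the theorem follows for every $r\geq r_0$. \qed

\smallskip
\textit{Proof of Theorem 2}. Take the gradient flow of a Morse function. Choose a flow box in which, after rescaling, the field is $\partial_t$ and $t$ is an affine function of the Morse function.

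For vector fields, insert the plug. The Morse function increases at every regular point outside the slab $0\leq t\leq1$. So the chain recurrent set consists of the critical points and a subset of $\Lambda\times\{0,1\}$. For nearby fields, upper semicontinuity and Lemma~\ref{plug} give the conclusion. The part in the plug is nonempty because some orbits are trapped.

For diffeomorphisms, take a time of the flow which acts in the box as $t\mapsto t+10$. Replace this map by
\[(x,t)\longmapsto\big(F_{\psi_x(t)}(x),\psi_x(t)\big).\]
Here $F_t=F$ for $t\in[-1,2]$, and $F_t=\id$ for large $|t|$. The diffeomorphism $\psi_x$ of $\R$ is $t+10$ for $x\notin V$, is a fixed map $\psi$ for $x\in0.7V$, and is a convex combination of the two in between. We take $\psi(t)<t$ on $(0,1)$, $\psi(t)>t$ off $[0,1]$, and $\psi(t)=t+10$ for large $|t|$, with $\psi'(0)$ very small and $\psi'(1)$ very large.

As before, the chain recurrent set consists of the critical points and a subset of $\frac12V\times\{0,1\}$. Lemmas~\ref{NH} and~\ref{invertible} finish the proof. \qed

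\section{Words that cancel their own errors}

\subsection{Scales, letters and errors}

From now on $r$ stands for $r_1$. Integers $d_1<d_2$, $K$ and $r>d_2$ will be fixed in this order in subsection 6.1, with $K\geq20$ even. After that, $N$ is a sufficiently large power of $2$. Put
\[\theta=N^{-1},\qquad\mu=N^{-K},\qquad\lambda=\mu^{20},\qquad m=\lceil\log^2N\rceil.\]

The letter $C$ denotes absolute constants, which may change from line to line. It is essential that they \textit{do not depend on $n,d_1,d_2,K,r,N$}. We use the following conventions.
\begin{itemize}
\item \textit{Bounded} means bounded independently of $N$.
\item $a\lesssim b$ means $a\leq(\log N)^cb$ with $c$ bounded.
\item A quantity is \textit{negligible} if it is $O(N^{-j})$ for every $j$. The sign $\approx$ means equality up to a negligible term.
\item An estimate holds on $\BB(\delta)$ if it holds on every ball about $0$ in $\mathbb C^n$ of radius $\lesssim\delta$. Real entire maps are extended by complexifying each real coordinate.
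\item An entire vector field has \textit{size} $A$ if it is $\lesssim A$ on $\BB(\theta^2)$.
\end{itemize}

The coordinates of $\xi\in\R^n$ are divided into three \textit{blocks} $\sZ,\sY,\sW$. Each block has a coordinate $\eta$, its \textit{hub}, and two more coordinates which we combine into a complex number $\zeta$. Besides these, $\sZ$ has coordinates $z,z'$ and $\sW$ has coordinates $w,w'$. The block $\sY$ has a coordinate $y$, the \textit{registers} $a,k,c_1,\dots,c_\nu$, and any number of spare coordinates. The absolute constant $\nu$ is found in subsection 5.3, and $n_0=\nu+16$.

The \textit{gates} are the following diffeomorphisms:
\begin{itemize}
\item multiplication of one coordinate by $2$, $\frac12$ or $-1$, and its translation by $\pm\mu$;
\item the shears $\xi_i\mapsto\xi_i\pm\xi_j$, where $i\neq j$ lie in one block and one of them is its hub;
\item in each block, $E_\alpha^{\pm1}:\zeta\mapsto e^{\pm\alpha\eta}\zeta$, for $\alpha\in\{1,\ii\}$;
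\item the \textit{cross shears} $\xi_i\mapsto\xi_i\pm\xi_j$, where one of $i,j$ is the hub of $\sY$ and the other is the hub of $\sZ$ or $\sW$.
\end{itemize}
The \textit{letters} are the gates and six symbols $I_0,I_1,R,G,T_0,T_1$ which act as the identity. We call $T_0,T_1$ the \textit{tests}. Let $S_b$ be the map that replaces the hub $\eta$ of $\sY$ by $b\mu+\mu^6\eta$.

We keep two copies of the alphabet, called sides $0$ and $1$. Two further identity letters, the \textit{crossings} $\chi$ and $\bar\chi$, lead from side $0$ to side $1$ and back. A \textit{word} $u$ is a path in this graph with two vertices. It is executed from left to right, and $[u]$ is the resulting map. For a word of gates and crossings, $\bar u$ is its formal inverse. A \textit{loop} is a word that ends on its initial side and has $[u]\approx\id$ on $\BB(\theta)$.

\begin{defn}
An \textit{$(\omega,\Omega)$-word} is a word of length $\lesssim1$ such that the map $\Phi$ of each prefix satisfies $|\Phi(0)|\lesssim\omega$ and, on $\BB(\theta)$, $\|D\Phi\|\lesssim1$ and $\|(D\Phi)^{-1}\|\lesssim\Omega$.
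\end{defn}

A \textit{system of errors} assigns to each letter $\gamma$ on each side, and to each crossing, a polynomial field $v_\gamma$ of degree $<r$ and size $1$. For $\gamma=T_b$ we require instead that $v_\gamma\circ S_b$ has size $1$. If each $\gamma$ is replaced by $\gamma\circ(\id+v_\gamma)$, then to first order $u=\gamma_1\cdots\gamma_l$ becomes $[u]\circ(\id+\err u)$, where
\[\err u=\sum_j[\gamma_1\cdots\gamma_{j-1}]^*v_{\gamma_j}.\]
All words constructed below are independent of the errors.

A \textit{class} is a block, or one of the unions $\sZ\cup\sY$ and $\sY\cup\sW$.

\begin{lem}\label{real}
Let $B$ be a class. Every element of a fixed compact subset of $SL(B)$, and every translation of $B$ by a vector of length $O(\mu)$, is $\approx[u]$ for a $(\mu,1)$-word $u$ of affine gates of $B$.
\end{lem}

\begin{proof}
Write $s_{ij}(t)$ for the shear $\xi_i\mapsto\xi_i+t\xi_j$. Commutators give all $s_{ij}(\pm1)$, and conjugation by a doubling gives $s_{ij}(\pm\frac12)$. For $l\geq2$ define $s_{ij}(2^{-l})$ recursively, as the commutator of $s_{ii'}(2^{-\lceil l/2\rceil})$ and $s_{i'j}(2^{-\lfloor l/2\rfloor})$. Its length is $O(l^2)$. A prefix contains at most three completed shears from each depth. Their parameters have bounded sum, so the prefixes and their inverses are bounded.

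Binary expansion to $m$ digits now gives all shears with bounded parameter, and hence the compact subset. The commutator of $s_{ij}(t)$ with the translation of $\xi_j$ by $\mu$ is a translation of $\xi_i$ by $\pm t\mu$.
\end{proof}

The constructions of this section will be used twice, with parameters
\[(\delta,\omega,d)=(\mu,\mu^{1/2},d_1)\quad\text{(outer)},\qquad(\delta,\omega,d)=(\mu^{1/2},\theta^3,d_2)\quad\text{(inner)}.\]
In both cases $\delta N^2/\omega\leq\mu^{1/4}$ and $\omega N^2\leq1/N$. Put $\Omega=\omega^{-d}\mu^{-C}$. A field is \textit{small} if on $\BB(\delta)$ it is
\begin{equation}\label{small}
\lesssim\mu^{d/4-C}+\Omega^2N^{-r}.
\end{equation}

\subsection{Loops with small error}

\begin{lem}\label{frames}
For each block $B$ there is a bounded number of $(\omega,\Omega)$-words $u_{B,l}$ of gates of $B$, with $u_{B,0}$ empty, such that every field $v$ on $B$ of size $1$ satisfies
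\[\Big|\sum_{l\geq0}[u_{B,l}]^*v\Big|\lesssim(\delta N^2)^d+\Omega N^{-r}\quad\text{on }\BB(\delta).\]
\end{lem}

\begin{proof}
Let $\mathcal J$ be the group of $r$-jets of diffeomorphisms fixing $0$, with linear part in $SL(B)$. Let $\mathfrak g$ be the span of the conjugates of $\mathfrak{sl}(B)$ under the subgroup generated by $SL(B)$ and $E_1$. It is a Lie algebra and an $SL(B)$-module.

For $X\in\mathfrak{sl}(B)$, the quadratic part of $E_1^*X-X$ is $\pm[\eta\zeta\partial_\zeta,X]$. The field $\eta\zeta\partial_\zeta$ is neither radial nor divergence free. So $\mathfrak g$ contains all quadratic fields. The brackets $[x_1^2\partial_1,x_1^j\partial_2]$ and $[x_1^2\partial_1,x_2^j\partial_1]$ show inductively that it contains both summands in each higher degree. Thus $\mathfrak g$ is the Lie algebra of $\mathcal J$. Multiplying one-parameter groups along a basis, we see that every element of $\mathcal J$ near the identity is a product of a bounded number of maps $E_1^{\pm1}$ and of matrices in a compact subset of $SL(B)$.

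Let $V$ be the space of polynomial fields on $B$ of degree $<r$. Let $p$ range over the grid $\{0,\dots,r\}^{\dim B}$, and $O$ over the diagonal matrices with entries $\pm1$. For $\epsilon\in\R$ and a family $\phi=(\phi_{p,O})$ in $\mathcal J$, let $\Psi(\epsilon,\phi)\in\operatorname{End}V$ send $v$ to the Taylor polynomial of
\[\sum_{p,O}\phi_{p,O}^*\big(O\,v(p+\epsilon O\,\cdot\,)\big).\]
Then $\Psi(0,\id)=0$. Vary $\phi_{p,O}$ in the direction $O_{ii}Y$, for one $p$ and all $O$. The derivative of $\Psi$ is
\[v\longmapsto-2^{\dim B}\,v_i(p)\,\partial_iY.\]
The functionals $v_i(p)$ span $V^*$, and $\partial_iY$ can be any element of $V$. So $\Psi$ is a submersion in $\phi$. We can therefore solve $\Psi(\epsilon,\phi)=T$, with $\phi$ near the identity, whenever $\epsilon$ and $T$ are close to $0$.

Take $\epsilon=\omega^{d-1}$, and let $T$ send $v(\omega\,\cdot\,)$ to $-\omega^dv_{<d}$, where $v_{<d}$ is the part of $v$ of degree $<d$. Then $\|T\|=O(\omega)$. The maps
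\[\Phi_{p,O}=\omega p+\omega^dO\phi_{p,O}\]
satisfy $\sum\Phi_{p,O}^*v=-v_{<d}$ for $v\in V$, up to terms of degree $\geq r$. By Lemma~\ref{real} they are given by $(\omega,\Omega)$-words, up to negligible terms. The translation by $\omega p$ is obtained by halving repeatedly, translating, and doubling back.

For a general $v$ of size $1$, all terms of degree $\geq r$ contribute $\lesssim\Omega(\omega N^2)^r$. Finally $|v-v_{<d}|\lesssim(\delta N^2)^d$ on $\BB(\delta)$.
\end{proof}

\begin{lem}\label{null}
Let the loop $u$ be an $(\omega,\mu^{-C})$-word whose error always has size $\mu^{-C}$. There is a loop $\mathcal N(u)$ which begins with $u$, is an $(\omega,\Omega^2)$-word, and has small error. It consists of copies of $u$ and of gates other than cross shears.
\end{lem}

\begin{proof}
Put $t_B=\prod_lu_{B,l}\bar u_{B,l}$, and consider
\[\prod_iu_{\sZ,i}\Big(\prod_ju_{\sY,j}\Big(\prod_lu_{\sW,l}\ (*)_{ijl}\ \bar u_{\sW,l}\Big)\bar u_{\sY,j}\Big)\bar u_{\sZ,i}.\]
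The displayed letters contribute the same error as a copy of $t_\sZ$ at the place $(0,0,0)$, a copy of $t_\sY$ at each $(i,0,0)$, and a copy of $t_\sW$ at each $(i,j,0)$. At each place insert $u$, followed by those of $t_\sZ,t_\sY,t_\sW$ which are not already counted there. The total error is then
\[\approx\prod_B\Big(\sum_l[u_{B,l}]^*\Big)\,\err(u\,t_\sZ t_\sY t_\sW),\]
and the last field has size $\Omega$. The three operators commute. The operator of $B$ makes the $B$-component small, by Lemma~\ref{frames} with the other variables as parameters. The other two operators act on that component only by substituting new parameters.
\end{proof}

\subsection{Rigidity of the gates}

An error that comes from a change of coordinates cannot be cancelled. We show that every other error can.

\begin{lem}\label{rigid}
There is a linear rule which assigns to the errors of the affine gates on a side $s$ a polynomial field $h_s$ of size $\mu^{-C}$, with the following property. Let $\gamma$ be a gate or a crossing, from side $s$ to side $s'$. Then there is an $(\omega,\Omega^2)$-word $\hat\gamma$ of gates and crossings, from $s$ to $s'$, such that
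\[[\hat\gamma]\approx\gamma\qquad\text{and}\qquad\err\hat\gamma-(h_s-\gamma^*h_{s'})\ \text{ is small}.\]
It contains cross shears only if $\gamma$ is one, and then only between the same two blocks.
\end{lem}

\begin{proof}
Partition the coordinates into the three blocks, merging two of them if $\gamma$ is a cross shear between them. Call a word \textit{basic} if it is a $(\mu,\mu^{-C})$-word of crossings and of gates that respect this partition.

For fields $p,q$ depending linearly on the errors, write $p\equiv q$ if
\[p-q=\err u-\err u'\]
for some basic loops $u,u'$, up to a term $\lesssim\mu^{-C}N^{-r}$ on $\BB(\delta)$. This relation is preserved by sums of $\lesssim1$ terms. It is preserved by pullback under a basic word $t$, because $[t]^*\err u\approx\err(tu\bar t)-\err(t\bar t)$. In particular the side of the loops does not matter. Two basic words $t,t'$ with the same ends and $[t]\approx[t']$ have equivalent errors: compare $t\bar t$ with $t'\bar t$.

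It suffices to prove $v_\gamma\equiv h_s-\gamma^*h_{s'}$. Indeed, if the difference is $\err u-\err u'$, write $\mathcal N(u)=uu''$ and take $\hat\gamma=u'u''\gamma$.

In the rest of the proof we use the variable $x=\xi/\mu$. The affine gates become independent of $N$, and $E_\alpha$ becomes $\zeta\mapsto e^{\alpha\mu\eta}\zeta$. Let $\tau_i$ be the unit translation of $x_i$.

\textit{Step 1: operators preserving $\equiv$.} We work on polynomial fields of degree $\leq r$. Call an operator \textit{admissible} if, up to negligible terms, it is a bounded integer combination of pullbacks by basic words. We claim that the following are admissible:
\begin{enumerate}
\item[(i)] bounded elements of the real algebra $\mathfrak A$ generated by the pullbacks by affine maps respecting the partition;
\item[(ii)] for a class $B$ of the partition, bounded linear maps from fields on $B$ to fields on $B$ of degree $\leq3$. Such a map is applied to the $B$-component, with the other variables as parameters, and the other components are sent to zero.
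\end{enumerate}
Let $A$ range over $\prod_BSL(B)$. Choose curves $A_j(t)$ such that the derivatives of the $A_j(t)^*$ at $0$ form a basis of the real span of the operators $A^*-1$. The sums $\sum_j(A_j(t_j)^*-A_j(0)^*)$ cover a neighborhood of $0$ in this span. So its bounded elements are admissible, by Lemma~\ref{real}. By complete reducibility, the span contains $1-\Pi$, where $\Pi$ is the invariant projection onto the span of the Euler fields of the classes. The algebra $\mathfrak A$ is spanned by pullbacks by fixed words of affine gates, since these words are Zariski dense. Hence $(1-\Pi)T$ is admissible for bounded $T\in\mathfrak A$.

Now $\mathfrak A$ contains the partial derivatives. It contains the projection onto the fields tangent to $B$ and independent of $x_B$, which form an eigenspace of the dilation of $B$. It acts on these fields by all matrices. This proves (ii) for maps with values of degree $0$.

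Let $Z$ multiply a hub $\eta$ of $B$ by $\mu$. It is given by a basic word. If $x_i$ is a coordinate of $B$ other than $\eta,\zeta$, then
\[(1-E_1^*)\,Z^*(x_i^j\partial_\eta)=x_i^j\,\zeta\partial_\zeta.\]
The $SL(B)$-translates of the right side span all homogeneous fields of degree $j+1$. Using this for $j=0,1,2$ proves (ii). Then real multiples of $\Pi$ are admissible, which proves (i).

At most three factors $Z$ occur in each term, and below we apply (i) and (ii) in succession only an absolute number of times. This is why $C$ remains absolute.

\textit{Step 2: the choice of $h_s$.} Here we use the partition into blocks, so that $h_s$ does not depend on $\gamma$. Subtracting $h_s-\gamma^*h_{s'}$ from every $v_\gamma$ changes the errors of loops negligibly. We make this subtraction in two stages.

Let $\Delta$ be a word of doublings which multiplies the three blocks by $8$, $16$ and $32$. The operator $\Delta^*$ is diagonal on monomial fields, and its fixed fields are the block diagonal linear ones. After a first subtraction we have $\err\Delta=Mx$, with $M$ block diagonal.

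Let $q$ be the factor of $\Delta$ on $x_i$. The words $\tau_i\Delta$ and $\Delta\tau_i^q$ give the same map. So
\[Me_i\equiv(Q-1)v_{\tau_i},\qquad Q=\Delta^*\sum_{j<q}(\tau_i^*)^j.\]
The operator $Q$ is triangular with respect to the degree. Its eigenvalue $1$ occurs only on the constant fields of the block of $x_i$, where $Q$ is the identity. Let $P$ be the spectral projection onto these fields. Applying $P$ and $(Q-1)^{-1}(1-P)$, we get $Me_i\equiv0$ and $v_{\tau_i}\equiv Pv_{\tau_i}$. By (ii), $Mx\equiv0$.

A second subtraction, with a block diagonal linear field, removes the constants $Pv_{\tau_i}$ and does not affect $\Delta$. This defines $h_s$. We now have $\err\Delta\equiv0$ and $v_{\tau_i^{\pm1}}\equiv0$ on both sides. We must show that $v_\gamma\equiv0$.

\textit{Step 3: linear gates and crossings.} Suppose $\gamma$ is not a cross shear. It commutes with $\Delta$, so $(1-\Delta^*)v_\gamma\equiv0$. Thus $v_\gamma\equiv Mx$ with $M$ block diagonal. The word $\tau_i^2\gamma$ gives the same map as $\gamma$ followed by an integer translation. Hence $Me_i\equiv0$ for all $i$, and $v_\gamma\equiv0$ by (ii).

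For a cross shear, repeat this argument with the dilation by $8$ on the merged class and by $16$ on the other block.

\textit{Step 4: the gate $E=E_\alpha$.} We may replace $v_E$ by its Taylor polynomial of degree $<r$. The gate $E$ commutes with $\zeta\mapsto2\zeta$, with $\zeta\mapsto\ii\zeta$, and with the doubling of each coordinate $x_j$ other than $\eta,\zeta$. Projecting onto the common fixed fields gives
\[v_E\equiv p(\eta)\partial_\eta+q(\eta)\,\zeta\partial_\zeta+\sum_jq_j(\eta)\,x_j\partial_j,\]
with $q$ complex. On such fields, $E^*$ subtracts $\alpha\mu\,p(\eta)\zeta\partial_\zeta$.

Let $H$ be the doubling of $\eta$. The words $HE$ and $EEH$ give the same map, so $(H^*-1-E^*)v_E\equiv0$. On the fields above, this operator is diagonalizable, with eigenvalues $2^l-2$ independent of $N$. Projecting onto its kernel gives
\[v_E\equiv v=p\,\big(\eta^2\partial_\eta-\tfrac{\alpha\mu}2\,\eta^2\zeta\partial_\zeta\big)+q\,\eta\zeta\partial_\zeta+\sum_jq_j\,\eta x_j\partial_j,\]
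where $p,q,q_j$ are now constants. As $E$ commutes with $\tau_j$, we have $q_j\eta\partial_j\equiv0$. By (ii) we may drop the last sum.

The word $L=\tau_\eta E\tau_\eta^{-1}E^{-1}$ gives the linear map $\zeta\mapsto e^{\alpha\mu}\zeta$, and $\err L\equiv(\tau_\eta^*-1)v$. The argument of Step 3 applies to $L$, with the real translations of Lemma~\ref{real}. So $(\tau_\eta^*-1)v\equiv0$. The constants $p$ and $q$ can be read from the constant and linear terms of this field. By (ii), $v\equiv0$. The loop $EE^{-1}$ then gives $v_{E^{-1}}\equiv0$.
\end{proof}

\subsection{Addresses}

A deterministic system has to remember its position in a word, and its errors will depend on that position. We now remove this dependence when it is polynomial.

For each letter $o\neq R$ define a word $W_o$ from side $0$ to side $1$.
\begin{itemize}
\item If $o$ is a gate, $W_o=\mathcal N(R)\,\hat\chi\,\hat o$.
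\item If $o$ is $I_0$, $I_1$ or $G$, then $W_o=\mathcal N(R)\,\hat\chi\,\mathcal N'(o)$. Here $\mathcal N'(o)$ is $\mathcal N(o)$ with its first letter moved to the end.
\item If $o=T_b$, let $s_b$ be the word of halvings, followed by a translation if $b=1$, which gives $S_b$. Take $\mathcal N(s_bT_b\bar s_b)$, move the initial $s_b$ to the end, and append $\hat\chi$.
\end{itemize}
For $o=T_b$, all estimates below are understood after composition with $S_b$ on the right. Note that this word begins with $T_b$. If it starts in $S_b\BB(\delta)$, then every occurrence of $T_b$ is executed in $S_b\BB(\omega)$.

\begin{prop}\label{address}
For each $o$ there is an $(\omega,\Omega^2)$-word $W_o^+$ from side $0$ to side $1$, with $[W_o^+]\approx o$ and the same first and last letters as $W_o$. It contains $G$, a test, or a cross shear between two given blocks only if $o$ is of that same kind.

The positions between its letters carry positive integer \emph{addresses} $\lesssim1$, all distinct, even for different $o$. Its two ends have address $0$.

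Suppose the error of a letter $\gamma$, executed from address $j$ to address $j'$, is $v'_\gamma(j)+v''_\gamma(j')$. Suppose $v'(j)$ and $v''(j)$ are polynomials of degree $<r$ in $j$, and are systems of errors for $0\leq j\leq1/\mu$. Then
\[\err W_o^+-(h_0-o^*h_1)\quad\text{is small},\]
where $h_s$ is obtained from $v'(0)+v''(0)$ by the rule of Lemma~\ref{rigid}.
\end{prop}

\begin{proof}
For errors independent of the address, $W_o$ has the stated error by Lemmas~\ref{null} and~\ref{rigid}. Lemma~\ref{rigid} also gives a word $W'$ which undoes $o$ and crosses back, such that $W_oW'$ is a loop with small error. We take
\[W_o^+=(W_oW')^MW_o.\]

Regard $W_oW'$ as a cyclic word with $T$ positions. A position interior to $W_o$ needs $M+1$ nonzero addresses, and every other position needs $M$. For each position of the second kind, take the partition of Lemma~\ref{prouhet} and multiply it by a new prime. Distribute its $T$ parts among the $T$ positions, give the part containing $0$ to the chosen position, and delete $0$. This defines $M$ and the addresses. They are distinct if the primes exceed all the numbers $T^r$, and the primes can be taken $\lesssim1$.

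For a polynomial $P$ of degree $<r$, the sum $\bar P$ of $P(j)-P(0)$ over the addresses of a position is the same for all positions. Put $v=v'(0)+v''(0)$. Up to negligible terms, $\err W_o^+$ is the error of $W_o$ for the system $v$, plus the error of $W_oW'$ for the system $Mv+\bar v'+\bar v''$. The latter is small.
\end{proof}

\section{A machine that simulates itself}

\subsection{Programs and machines}

\begin{defn}
A \textit{program} is a finite directed graph whose edges are labeled by letters other than $R$. Each vertex has at most one outgoing edge, or exactly two labeled $T_0,T_1$. Each vertex has at most one incoming edge, or exactly two labeled $I_0,I_1$.
\end{defn}

Given a program $\Gamma$, replace each edge $c\to c'$ with label $o$ by a path spelling the outer word $W_o^+$. Name the vertex at address $j$ by $(c,j)$ on side $0$, and by $(c',j)$ on side $1$. Relabel $R,\chi,\bar\chi$ as $I_0$. The names are distinct, and the result is again a program, denoted by $\Gamma^+$.

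\begin{defn}
A \textit{machine} is a finite directed graph in which each edge $e$ has a box $U_e\subset\R^n$ and a map $f_e$. Unless stated otherwise, $f_e$ is the identity, and $U_e$ is centered at $0$ with half-width $\mu^{-7}$ in the registers and $\theta$ in the other coordinates. There are four kinds of vertices.
\begin{itemize}
\item A \textit{dispatch} on a register $j$. Its outgoing edges are indexed by some of the \textit{digits} $i\in\{0,\dots,\mu^{-1}-1\}$. In the coordinate $j$, the box has center $\mu^{-5}i$ and half-width $\theta$. The edge carries a new digit $i'$ and a map $\gamma$, which is the identity or a gate involving no other register. We set
\[f_e(x)=\gamma(x-\mu^{-5}i\,e_j)+\mu^{-5}i'e_j.\]
\item A \textit{test}, with edges indexed by one or both of $b=0,1$. In the hub of $\sY$, the box has center $b\mu$ and half-width $\mu^6\theta$.
\item The \textit{guard}, with one edge. Its box has half-width $\theta^2$ in the block $\sW$.
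\item The \textit{seed}, with no incoming edge and one outgoing edge, for which $f_e(x)=\lambda x/2$.
\end{itemize}
\end{defn}

We write points as $\mu^{-5}\mathbf d+\xi$, where $\mathbf d$ is a vector of digits in the registers. Apart from the seed, an edge changes at most one digit and applies its gate to $\xi$.

Place the vertices in far apart regions of $\R^n$. A machine then becomes a map $f$ on a union $U$ of disjoint boxes, as in Theorem 3. The box $U_*$ is that of the seed.

\subsection{The program of a machine}

Given a machine, we construct a program $\Gamma$ which imitates it in the variable $x=\xi/\lambda$.

\subsubsection{Trigonometric shears}

Let $i\neq j$, and let $\sum_lc_le^{\ii lt}$ be a finite sum with real coefficients, symmetric in $l$, and $\sum|c_l|\leq\mu$. We need a word for
\[\xi_j\longmapsto\xi_j+\sum_lc_le^{\ii l\xi_i}.\]
Conjugate by a signed permutation inside the block of $j$, so that $\xi_j=\operatorname{Re}\zeta$. If $i$ lies in the same block, arrange also that $\xi_i$ is the hub $\eta$, and put $E=E_\ii$. Otherwise let $E$ be the commutator of $E_\ii$ with the shear $\eta\mapsto\eta+\xi_i$. We write this shear as an iterated commutator of gates directed from $i$ towards $\eta$.

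In both cases $E$ multiplies $\zeta$ by $e^{\ii\xi_i}$. For each term of the sum, execute $E^{-l}$, then translate $\operatorname{Re}\zeta$ by $c_l$ using Lemma~\ref{real}, then execute $E^l$. Larger multiples of the sum are obtained by repeating the whole word. A shift of the argument is obtained by conjugating with a translation.

\subsubsection{Reading}

Consider a dispatch or test vertex. Its boxes are distinguished by one coordinate $x_j$. Their centers are multiples of $\varsigma=\mu^{-5}$ or $\varsigma=\mu$ respectively, and their half-width is $\theta\mu^5\varsigma$. Put
\[\beta(t)=\Big|\frac1J\sum_{l=0}^{J-1}e^{\ii l\lambda t}\Big|^8,\qquad J=\frac1{\mu\lambda\varsigma}.\]
This trigonometric polynomial has nonnegative coefficients with sum $1$. It is $1+O(\mu^8)$ for $|t|\leq\mu^5\varsigma$, and $O(\mu^8)$ for $\varsigma/2\leq|t|\leq\mu^{-9}$. Both estimates persist for $|\operatorname{Im}t|\leq\mu^5\varsigma$.

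The \textit{reading} tries the outgoing edges in turn. For the edge with center $p$, it adds $\mu\beta(x_j-p)$ to the $\sY$-hub of $\xi$, branches along $T_0$ or $T_1$, and subtracts the same quantity. After $T_1$ the edge is selected. After $T_0$ the next edge is tried, and if there is none the path ends. When $x_j$ is itself the hub, each trial is conjugated by a signed exchange of the hub with $y$. Only gates of $\sY$ are used.

\subsubsection{Checks}

For a half-width $\ell$ put
\[\rho_\ell(t)=\frac1J\sum_{l=1}^J\sin^{2m}(l\lambda t),\qquad J=\frac1{4\lambda\ell}.\]
The absolute values of its coefficients have sum at most $1$. It is negligible for complex $|t|\leq\frac32\ell$. For real $t$ we have $0\leq\rho_\ell\leq1$, and
\begin{equation}\label{lower}
\rho_\ell(t)\geq1/m\qquad\text{if }\ 7\ell\leq|t|\leq N^{-1/2}/\lambda.
\end{equation}
Indeed, the points $l\lambda|t|$ then fill an interval $[0,T]$ with $T\geq7/4>\pi/2$, with spacing at most $N^{-1/2}$. A proportion of order $m^{-1/2}$ of them lie within $m^{-1/2}$ of $\pi/2+\pi\mathbb Z$.

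Put $\kappa=\mu^{-8}$, and let $p_i,\ell_i$ be the centers and half-widths of $U_e$. We define four maps of $x$:
\begin{align*}
\mathcal A&:\ z'\mapsto z'+\lambda^{-1}\rho_\kappa(z),\quad\text{then}\quad z\mapsto z+\lambda^{-1}\!\!\sum_{i\in\sZ\cup\sY,\ i\neq z}\!\!\rho_\kappa(x_i);\\
\mathcal B&:\ y\mapsto y+\mu^{-9}\sum_{i\in\sW}\rho_\kappa(x_i);\\
\mathcal L_e&:\ w'\mapsto w'+\mu^{-9}\rho_{\ell_w}(w),\quad\text{then}\quad w\mapsto w+\mu^{-9}\sum_{i\neq w}\rho_{\ell_i}(x_i-p_i);\\
\mathcal P&:\ y\mapsto y+\mu^{-9}\sum_{i\in\sW}\rho_{\theta^2}(x_i).
\end{align*}
Put $\mathcal H=\mathcal A\circ\mathcal B\circ\mathcal A$. All these maps are compositions of trigonometric shears. The maps $\mathcal H$ and $\mathcal L_e$ are $\approx\id$ on $U_e$, and $\mathcal P\approx\id$ on the box of the guard.

Their purpose is to expel stray orbits. The map $\mathcal L_e$ records in $\sW$ any departure from the box. Then $\mathcal B$ passes it to $\sY$, and $\mathcal A$ turns it into a displacement that is visible at the previous scale.

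\subsubsection{Columns}

For each vertex $s$ of the machine, $\Gamma$ has an \textit{entry vertex} $[s]$. The \textit{column} of an edge $e:s\to s'$ is the path from $[s]$ to $[s']$ consisting of:
\begin{enumerate}
\item the reading, up to the selection of $e$ (omitted for the guard and the seed);
\item the letter $G$;
\item the words for $\mathcal H$, $\mathcal L_e$, $\mathcal H$;
\item a word for $f_e$, or for $\mathcal P$ if $e$ is the edge of the guard;
\item a path of letters $I_0,I_1$ along which the columns ending at $[s']$ merge, one at a time.
\end{enumerate}
In item 4, a linear gate stands for itself, and $E_\alpha^{\pm1}$ is replaced by $E_\alpha^{\pm1/\lambda}$. Translations are powers of words from Lemma~\ref{real}, and the seed uses halvings. For item 5 we use a chain of $I_0$-edges indexed by all edges of the machine, which the column of $e$ joins at its own index by an $I_1$-edge.

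Let $\hat U_e$ be the complex neighborhood of $U_e$ of width $\ell_i/m$ in the coordinate $i$.

\begin{lem}\label{column}
The column of $e$ has length $\lesssim\mu^{-C}$ if the machine has $\lesssim\mu^{-C}$ edges. For $x\in\hat U_e$, it sends $\lambda x$ to a point $\approx\lambda f_e(x)$. Each prefix $\Phi$ satisfies $|\Phi(\lambda x)|\lesssim\mu$, and $D\Phi(\lambda x)$ and its inverse are $\lesssim\mu^{-C}$. Before each letter $T_b$ we have $|S_b^{-1}\Phi(\lambda x)|\lesssim\mu$.
\end{lem}

\begin{proof}
All frequencies, and all numbers of terms and repetitions, are $\lesssim\mu^{-C}$. By the choice of $\hat U_e$, all exponentials that occur are bounded. So the partial sums in a trigonometric shear are $O(\mu)$. The completed shears of the checks are negligible, and those of the reading are undone. This gives the bounds on prefixes. At a letter $T_b$ the hub is $b\mu+O(\mu^9)$, which gives the last assertion.
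\end{proof}

For real $x$, the assertions about the reading need only that $|x|\lesssim\kappa$ and that the tested coordinate is within eight half-widths of its center in $U_e$.

\subsection{The machine of a program}

We now describe a machine which runs $\Gamma^+$, executing each label $o$ by the inner word $W_o^+$. The current vertex $(c,j)$ of $\Gamma^+$ is stored in the digits: $j$ in the register $k$, and a code of $c$ in $c_1,\dots,c_\nu$. Registers used as work space hold $0$ between computations. The register $a$ holds the inner address at which the current letter starts.

Each letter is executed by a \textit{routine}. No routine dispatches on $a$.
\begin{itemize}
\item A gate not involving $a$, or a letter $I_b$, is executed by one dispatch which keeps the digit. It dispatches on the register involved, or on $k$ if there is none.
\item The letter $G$ is executed by the guard.
\item The crossings in $W_o^+$ replace the stored vertex of $\Gamma^+$ by its successor or predecessor along the edge labeled $o$.
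\item The letters $R,T_0,T_1$ all call one routine, \textit{Read}. It computes the label $o$ of the edge leaving the stored vertex. If the labels are tests, it passes through a test vertex to determine $o=T_b$. It exits to a vertex $\mathsf D_o$. If the digits do not code a vertex with an outgoing edge, it has no continuation.
\end{itemize}

The other routines exit to a vertex $\mathsf D$. The vertices $\mathsf D$ and $\mathsf D_o$ dispatch on $a$, and we call their edges \textit{light}. The vertex $\mathsf D_o$ has an edge for each address of $W_o^+$ at which $R$ or a test starts, including $0$. The vertex $\mathsf D$ has an edge for each other address.

A light edge writes the next address in $a$ and leads to the routine of the next letter. If the next address is $0$, it leads to Read. If the next letter is a gate involving $a$, the light edge applies this gate itself and leads to $\mathsf D$.

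\begin{prop}\label{self}
For an absolute constant $\nu$ and all large $N$, there is a machine with $O(1/\mu)$ edges which runs, in this way, its own program $\Gamma$. From any initial digits, each routine ends or has no continuation after at most $\mu^{-C}$ steps. The entry vertex of the seed has code $0$.
\end{prop}

\begin{proof}
Consider a Turing machine with a binary tape of $c_0\log_2(1/\mu)$ cells, which can query the bits of a table $\mathcal T$ of length $\lesssim1$. Cut the tape into pieces of $\frac12\log_2(1/\mu)$ cells. One digit can hold a piece together with the position of the head in it. A step is then performed by at most two dispatch edges. A query is one dispatch, whose target depends on the requested bit.

Use further registers as a clock, with capacity larger than the number of configurations. The clock advances at each step, has no edge on overflow, and is cleared on exit. The number of registers depends only on $c_0$. Each edge of this graph is determined by a fixed elementary rule from the transition table and from $\mathcal T$, \textit{without running the Turing machine}.

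Let $\mathcal T$ list the parameters, the addressed inner and outer words, the words from Lemma~\ref{real} used in subsection 5.2, and the transition table of a Turing machine. Only $\lesssim1$ different coefficients occur in subsection 5.2, when the sums defining $\beta$ and $\rho_\ell$ are expanded term by term. So $\mathcal T$ has length $\lesssim1$. These data determine a machine as above, to which we add the seed, with its edge leading to Read. They therefore determine $\Gamma$ and $\Gamma^+$.

A column is made from tabulated words by repetitions nested to an absolute depth, each with at most $\mu^{-40}$ rounds. So a vertex of $\Gamma$ is specified by an absolute number of integers below $\mu^{-40}$. Finding the next vertex only requires advancing these counters and looking up an edge of the machine. Hence one algorithm, independent of $N$ and of the contents of $\mathcal T$, recognizes the vertices of $\Gamma^+$ and computes their outgoing edges, in space $c_0\log_2(1/\mu)$ with $c_0$ absolute. It finds predecessors by exhaustive search.

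Write the transition table of this algorithm into $\mathcal T$. The resulting machine runs its own program. The coding may be chosen so that the entry of the seed is $0$.
\end{proof}

This machine is the map $f$ of Theorem 3.

\section{Absence of periodic orbits}

\subsection{Renormalization}

For a vertex $s$ of the machine, let $\mathbf d_s$ be the digits coding $([s],0)$, with $a=0$. Put $\Lambda_s(x)=\mu^{-5}\mathbf d_s+\lambda x$, regarded as a point at the initial vertex of Read. The \textit{tower} of an edge $e:s\to s'$ is the path $e_1,\dots,e_q$ of the machine which executes the column of $e$. We have $2\leq q\lesssim\mu^{-C}$, and
\[f_{e_q}\circ\dots\circ f_{e_1}\circ\Lambda_s\approx\Lambda_{s'}\circ f_e\quad\text{on }\hat U_e.\]

Write a perturbation as $g_e=f_e\circ(\id+v_e)$, and put
\[\|v\|=\max_e\,\max_{|\beta|\leq r}\,\sup_{U_e}\ \ell^\beta|\partial^\beta v_e|,\]
where $\ell$ is the vector of half-widths of $U_e$.

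\begin{prop}\label{renorm}
One can choose absolute constants $d_1,d_2,K,r$, and a negligible $\epsilon_0>0$, such that the following holds for large $N$. If $\|v\|\leq\epsilon_0$, there are embeddings $\Lambda_s^g\approx\Lambda_s$ such that the $g$-orbit of $\Lambda_s^g(U_e)$ follows the tower of $e$ inside $\frac12U$, and
\[(\mathcal Rg)_e=(\Lambda_{s'}^g)^{-1}\circ g_{e_q}\circ\dots\circ g_{e_1}\circ\Lambda_s^g\]
is again a perturbation of $f$ of norm at most $\epsilon_0$.
\end{prop}

\begin{proof}
We shall take $K\geq6d_2$. Then $\Omega^2\leq\mu^{-C}$ for the inner words, while $\Omega^2=\mu^{-d_1-C}$ for the outer words.

\textit{Step 1: the floors.} Let $\phi_j=f_{e_{j-1}}\circ\dots\circ f_{e_1}\circ\Lambda_s$. By Lemma~\ref{column}, the letters of $\Gamma$ are executed with $\xi\in\BB(\mu)$. So those of $\Gamma^+$ are executed in $\BB(\mu^{1/2})$, and the edges of the machine in $\BB(\theta^3)$. At tests the same holds for $S_b^{-1}\xi$.

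Measure each coordinate in units of the half-width of its box. Then $\phi_j(\hat U_e)$ lies within $\lesssim1/N$ of the center of $U_{e_j}$. By Cauchy's estimates, the derivatives of $\phi_j$ of orders $1$ to $r$ are $\lesssim1/N$ on $U_e$, in these units. Also $(D\phi_j)^{-1}$ is $\lesssim\mu^{-d_1-C}$, together with its derivatives in these units.

\textit{Step 2: the first order term.} We claim that there are polynomial fields $h_s$, of norm at most $N^{O(1)}\|v\|$, such that
\begin{multline}\label{linear}
\Big\|\sum_j\phi_j^*v_{e_j}-(h_s-f_e^*h_{s'})\Big\|\\
\lesssim\big(\mu^{d_1/4-C}+\mu^{d_2/4-d_1-C}+\mu^{-d_1-C}N^{-r}\big)\|v\|.
\end{multline}
Normalize $\|v\|=1$. Replace each $v_e$ by its Taylor polynomial of degree $<r$ at the center of $U_e$. On a floor, the $i$-th derivative of the remainder is $\lesssim N^{i-r}$. So its composition with $\phi_j$ has norm $\lesssim N^{-r}$, and the remainders are covered by the last term of~\eqref{linear}. We treat the polynomial errors of the routines and of the light edges separately.

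Fix an edge of $\Gamma^+$, with label $o$. The path followed by a routine depends on the stored vertex, but not on the address in $a$. Hence the total error of the routine is a polynomial of degree $<r$ in $\xi$ and in that address. It has size $\mu^{-C}$, after composition with $S_b$ in the case of a test. Apply Proposition~\ref{address} to the inner word, the two sides being the two ends of the edge.

The routines contribute $h-o^*h'$, plus a term bounded by $\mu^{-C}$ times~\eqref{small}. The field $h$ depends only on the initial vertex, and $h'$ is given by the same rule at the final vertex. So these terms telescope along the column. The small terms, pulled back to $\hat U_e$, are covered by the last two terms of~\eqref{linear}.

Now consider the light edges used for an edge $(c,j)\to(c',j')$ of $\Gamma^+$ with label $o$. Their sequence depends only on $o$, and their errors are polynomial in the stored digits. So their total contribution has the form
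\[v'_o(c,j)+v''_o(c',j'),\]
polynomial of degree $<r$ in $j$ and $j'$. These fields have size $\mu^{-C}$, again after composition with $S_b$ for a test. Truncating them in $\xi$ at degree $r$ costs a term like the last one in~\eqref{linear}.

Apply Proposition~\ref{address} to the outer word of each edge of $\Gamma$. Once more we get telescoping terms, and small terms covered by the first and last terms of~\eqref{linear}.

What survives the two telescopings depends only on $[s]$ and $[s']$, and defines $h_s$ and $h_{s'}$. Cauchy's estimates on $\hat U_e$ give the bounds on derivatives. This proves~\eqref{linear}.

Now choose $d_1$, then $d_2$, then $K$, then $r$, so that each of the three terms in~\eqref{linear} is at most $\mu$.

\textit{Step 3: the nonlinear terms.} Put $\Lambda_s^g=\Lambda_s\circ(\id-h_s)$, and let $\tilde\phi_j$ be the floors for $g$. The unperturbed partial compositions along the tower have derivatives of order $\leq r+2$ bounded by $N^{O(1)}$, on $N^{-O(1)}$-neighborhoods of the floors. Replace the maps $f_{e_j}$ by $g_{e_j}$ one at a time, and use Taylor's formula for the unperturbed composition that follows each replacement.

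For negligible $\|v\|$, this gives inductively $\|\tilde\phi_j-\phi_j\|\leq N^{O(1)}\|v\|$. It also shows that the perturbation term of $\mathcal Rg$ is
\[\sum_j(D\phi_j)^{-1}\,v_{e_j}\circ\tilde\phi_j-(h_s-f_e^*h_{s'}),\]
up to $N^{O(1)}\|v\|^2+\epsilon_1$, where $\epsilon_1>0$ is negligible and independent of $v$.

The difference $v_{e_j}\circ\tilde\phi_j-v_{e_j}\circ\phi_j$ has norm at most $N^{O(1)}\|v\|^2$, except for the terms containing $D^rv_{e_j}$. These contain $r$ first derivatives of a floor, so they are $\lesssim N^{-r}\|v\|$. They are covered by the last term of~\eqref{linear}.

Hence the new norm is at most $\frac12\|v\|+N^{O(1)}\|v\|^2+\epsilon_1$. Take $\epsilon_0=4\epsilon_1$.
\end{proof}

\subsection{Every complete orbit is renormalizable}

It remains to exclude orbits which stay in $U$ but not in the towers. Put $\tilde f_e=f_e\circ\mathcal L_e$, except that $\tilde f_e=\mathcal P\circ\mathcal L_e$ for the guard. These are diffeomorphisms of $\R^n$, and $\tilde f_e\approx f_e$ on $U_e$. Let $U'_e$ be the box $8U_e$, with its half-width in $w'$ changed to $20\theta$.

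\begin{defn}
A \textit{loose orbit} is a bi-infinite path $(e_t)$ of the machine, with points $x_t\in U'_{e_t}$ such that $x_{t+1}\approx\tilde f_{e_t}(x_t)$, uniformly in $t$.
\end{defn}

\begin{prop}\label{loose}
For large $N$, a loose orbit lies in $\frac12U$, and its path is a concatenation of towers. The initial points of these towers, rescaled by $\Lambda_s^{-1}$, form again a loose orbit. The new negligible tolerance depends only on the old one.
\end{prop}

\begin{proof}
\textit{Step 1: the digits.} The maps $\mathcal L_e$ and $\mathcal P$ do not move the registers. Up to negligible terms, a register changes only at a dispatch on it, and is then left within $20\theta$ of the site of its new digit. So the path obeys the digital rules of the machine.

Routines end within $\mu^{-C}$ steps, and light edges advance the address. Thus, from any time, within $\mu^{-C}$ steps the path calls Read with $a=0$. There the digits must code a vertex of $\Gamma^+$, and from then on the machine runs $\Gamma^+$ correctly.

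We may start arbitrarily far in the past. So the whole path follows a bi-infinite path of $\Gamma$. This is a concatenation of columns, none of which belongs to the seed. At all times every coordinate of $\xi$ is at most $20\theta$. In the rest of the proof $x=\xi/\lambda$, so that the upper restriction on $|t|$ in~\eqref{lower} always holds.

\textit{Step 2: comparison with the exact maps.} The map $\mathcal L_e$ moves only $w$ and $w'$. The map $\mathcal P$ moves only $y$, and occurs only in the execution of the letter $G$. Over one letter $o$ of $\Gamma$, Proposition~\ref{address} therefore gives:
\begin{enumerate}
\item[(a)] the new $\sZ$-coordinates are $\approx$ those of $o(\xi)$;
\item[(b)] the same holds for $\sY$, unless $o$ is $G$ or a cross shear between $\sY$ and $\sW$.
\end{enumerate}
For $o=T_b$ we use here that the first test edge puts $\xi$ in $S_b\BB(\theta)$. We shall also use:
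\begin{enumerate}
\item[(c)] as long as the exact $f$-orbit along the same edges stays in $\frac14U$, forward or backward, the loose orbit is negligibly close to it.
\end{enumerate}
This holds because $\tilde f_e^{\pm1}\approx f_e^{\pm1}$ near the exact orbit. On each stretch where we apply it, the length and the Lipschitz constants of the exact partial compositions are $N^{O(1)}$. So negligible errors remain negligible.

\textit{Step 3: the blocks $\sZ$ and $\sY$.} By (a) and (b), each word for $\mathcal A$ acts correctly on $\sZ\cup\sY$. Its increments are at most $40\theta/\lambda$. By~\eqref{lower}, all coordinates of $x$ in $\sZ\cup\sY$ except $z'$ are at most $7\kappa$ before $\mathcal A$. All except $z$ are at most $7\kappa$ after it.

Between two consecutive words $\mathcal A$, the coordinates $z,z'$ can be changed only by the single gate of some $f_e$. This follows from (a), because the shears in $\mathcal L_e$ are directed away from $\sZ$. A gate changes at most one of $z,z'$. It multiplies it by $2$, $\frac12$ or $-1$, or adds to it $\pm\mu$ or $\pm\eta$.

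So the bound on $z$ before the next $\mathcal A$ bounds it after the previous one, and the bound on $z'$ passes forward. Hence all coordinates of $x$ in $\sZ\cup\sY$ are at most $20\kappa$ at both ends of every $\mathcal A$.

\textit{Step 4: the block $\sW$.} Fix the column of an edge $e$. The execution of its letter $G$ ends with the guard and one light edge. At the guard, the $y$-coordinate of $\xi$ changes by at most $40\theta$. By the definition of $\mathcal P$ and~\eqref{lower}, the $\sW$-coordinates of $\xi$ are at most $8\theta^2$ just after it. By Step 3, the others are at most $21\lambda\kappa$.

From this point through $\mathcal H,\mathcal L_e,\mathcal H$, the exact orbit has $|\xi|\lesssim\theta^2$. Indeed the increments of $\mathcal B$ and $\mathcal L_e$ are $O(\lambda\mu^{-9})$ in $\xi$, and those of each $\mathcal A$ are nonnegative and bounded by Step 3. No guard or test occurs. So (c) applies, successively, to all these words.

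Each $\mathcal B$ lies between two words $\mathcal A$, so it changes $y$ by at most $40\kappa$. By~\eqref{lower}, the $\sW$-coordinates of $x$ are at most $7\kappa$, both before and after $\mathcal L_e$. So the increments of $\mathcal L_e$ are at most $15\kappa$. Let $x^-$ and $x^+$ be its input and output. Using~\eqref{lower} once more, we find that, up to negligible terms,
\begin{equation}\label{boxes}
x^-\in7U_e\ \text{ except in }w',\qquad x^+\in7U_e\ \text{ except in }w.
\end{equation}

\textit{Step 5: the rest of the column.} The map $\mathcal H$ changes only $y,z,z'$. By~\eqref{boxes}, the hubs of $x$ are $O(\theta)$ when the word for $f_e$ or $\mathcal P$ begins, and all coordinates are $O(\kappa)$. So (c) applies to this word and to the merging path. At the end of every column, and hence at its beginning, $|x|=O(\kappa)$.

Just after the letter $G$ we now know that $|x|=O(\kappa)$. Applying (c) backward shows that $G$ is executed correctly. By (b), the reading acts as the identity on $\sY$. So the tested coordinate has, at the beginning of the column, the same value as in $x^-$. By~\eqref{boxes} and the remark after Lemma~\ref{column}, (c) applies to the reading too.

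Thus the loose orbit follows an exact orbit in $\frac14U$ along each column, and lies in $\frac12U$.

\textit{Step 6: the induced orbit.} Between $x^+$ and the point $x^-$ of the next column, $w$ and $w'$ are changed only by one gate. As in Step 3, \eqref{boxes} gives $|w|\leq15\theta$ at $x^+$, and $|w'|\leq15\theta$ at $x^-$.

So all coordinates of $x^\pm$ are less than $\kappa/2$, where $\mathcal H^{\pm1}\approx\id$. The column therefore begins at a point $\approx x^-$, which lies in $U'_e$. It ends at a point $\approx\tilde f_e(x^-)$.
\end{proof}

\subsection{Proof of Theorem 3}

\textit{Proof of Theorem 3}. Fix $N$ large. Let $\mathcal U$ be the set of perturbations with $\|v\|\leq\epsilon_0$. It is a $C^r$ neighborhood of $f$, and $\mathcal R(\mathcal U)\subset\mathcal U$ by Proposition~\ref{renorm}.

Let $g\in\mathcal U$. A bi-infinite orbit of $g$ in $U$ is a loose orbit. By Proposition~\ref{loose} it lies in $\frac12U$. This is item 1.

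Its induced sequence is again a loose orbit. A second application of Proposition~\ref{loose} shows that this sequence also lies in $\frac12U$. Since $\Lambda_s^g\approx\Lambda_s$, the initial point of each tower belongs to the corresponding set $\Lambda_s^g(U_e)$. These points therefore give a bi-infinite orbit of $\mathcal Rg$ in $U$.

If the orbit of $g$ is periodic, so is its division into towers, which is read from the digits. Then $\mathcal Rg$ has a periodic orbit of at most half the period. Choosing the least period that occurs for any element of $\mathcal U$, we get a contradiction. This is item 2.

Finally let $s$ be the seed, so that $\Lambda_s(x)=\lambda x$. For $x\in U_*$ we have $g(x)=\Lambda_s^g(x')$ with $x'\approx x/2$, so $x'\in U_*$. Suppose that, for every element of $\mathcal U$, every point of $U_*$ can be iterated $l$ times. Apply this to $\mathcal Rg$ and $x'$. By Proposition~\ref{renorm}, the orbit of $g(x)$ runs through $l$ towers inside $\frac12U$. So $x$ can be iterated more than $l$ times. Induction on $l$ gives item 3. \qed

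\end{document}
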